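\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}

\begin{document}
\title[Coarse and uniform embeddings into operator ideals]{Coarse and uniform
embeddings of symmetric function spaces into operator ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B80, 46B85, 46E30, 47B10}

\begin{abstract}
Let $2<p<\infty$ and $2\le r\le q<\infty$. We prove that $L_p(0,1)$ embeds
coarsely (or uniformly) into the ideal $C_F$ of some $r$-convex and $q$-concave
symmetric sequence space $F$ if and only if $q/r\ge p/2$. In particular,
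$L_p(0,1)$ embeds neither coarsely nor uniformly into the Schatten class $C_p$,
which is a nonlinear form of a theorem of Arazy and Lindenstrauss. The
obstruction applies to a wide class of symmetric function spaces, and it excludes
as targets all Orlicz ideals and all Lorentz--Schatten ideals of Rademacher
type~$2$.
\end{abstract}
\maketitle

\section{Introduction}

Our starting point is the theorem of Arazy and Lindenstrauss
\cite[Theorem 6]{AL} that, for $2<p<\infty$, no subspace of the Schatten class
$C_p$ is isomorphic to $L_p(0,1)$. Astashkin, Huang and Sukochev \cite{AHS} asked
more generally when a symmetric function space $E(0,1)$ embeds into the ideal
$C_F$ of a symmetric sequence space $F$. Their main results concern spaces $E$
between $L_2$ and $L_\infty$, and spaces $F$ which are $r$-convex and $q$-concave
with $2<r\le q<\infty$. The question on Lorentz spaces left open there has since
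been settled by Huang, Sukochev and Zanin \cite{HSZ}, and Gao and Huang \cite{GH}
completed the picture for the whole Lorentz scale. All these results concern
linear maps. Here we ask:
\begin{center}
\emph{does $E(0,1)$ embed into $C_F$ as a metric space?}
\end{center}

For a map $f$ between Banach spaces put
$$
\rho_f(t)=\inf_{\|x-y\|\ge t}\|f(x)-f(y)\|,\qquad
\omega_f(t)=\sup_{\|x-y\|\le t}\|f(x)-f(y)\|.
$$
The map is a \emph{coarse embedding} if $\omega_f$ is finite and
$\rho_f(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if
$\rho_f>0$ on $(0,\infty)$ and $\omega_f(t)\to0$ as $t\to0$.

For $p\le2$, Schoenberg's theorem gives embeddings of both kinds of $L_p$ into
$\ell_2$, and hence into every $C_F$. Let $p>2$. The metric cotype of Mendel and
Naor \cite{MN08} excludes embeddings into $C_q$ for $1<q<p$. For $q\ge p$, no
invariant of finite subsets can do so, since $(L_p,\|x-y\|^{p/q})$ is isometric to
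a subset of $L_q$ \cite{MN04}. For the commutative target $\ell_p$, Kalton and
Randrianarivony \cite{KR} excluded embeddings which are bi-Lipschitz for large
distances (see also \cite{Ba}), and \'Swi\c{e}cicki \cite{Sw} excluded equivariant
coarse embeddings. The case of general coarse embeddings into $\ell_p$ is stated as
Problem~24 in \cite{BL}. Operator ideals present a further difficulty, because
$C_p$ contains $\ell_2$ and even $(\ell_2\oplus\ell_2\oplus\cdots)_p$.

Our main result shows that the answer is governed by the \emph{ratio} of the
concavity and convexity exponents of $F$.

\begin{theorem}\label{main}
Let $2<p<\infty$ and $2\le r\le q<\infty$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $L_p(0,1)$ embeds coarsely into $C_F$ for some $r$-convex and $q$-concave
symmetric sequence space $F$.
\item $L_p(0,1)$ embeds uniformly into $C_F$ for some such $F$.
\item The metric space $(L_p(0,1),\|x-y\|^{2/r})$ admits a bi-Lipschitz embedding
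into some such $F$.
\item $q/r\ge p/2$.
\end{enumerate}
In particular, $L_p(0,1)$ embeds neither coarsely nor uniformly into $C_q$ for any
$2\le q<\infty$.
\end{theorem}

Section \ref{pr} fixes the notation and collects the tools.

Section \ref{neg} establishes the obstruction for general symmetric function
spaces (Proposition \ref{prp}). We perturb a random function on a small random
set and study the singular values of the resulting increment of the embedding.
Its large singular values come from a Hilbert-space-valued map, which does not
detect small random sets. This is a nonlinear counterpart of an idea in
\cite{AL}. Its small singular values are controlled by hiding the perturbed
function among many independent copies. The remaining singular values are
estimated by Ramsey's theorem, in the spirit of \cite{KR}.

Section \ref{pos} constructs embeddings for $q/r\ge p/2$ from classical
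ingredients.

Section \ref{app} contains the proof of Theorem \ref{main} and the applications
to Lorentz and Orlicz ideals, for which no restriction on the ratio is needed. For
example, \emph{if $2<p_1,p_2<\infty$ and $2\le q_2<\infty$, then
$L_{p_1,q_1}(0,1)$ embeds neither coarsely nor uniformly into $C_{p_2,q_2}$.}
Theorems 5.1 and 5.2 of \cite{AHS} thus hold for nonlinear maps, and without the
hypotheses that link the two spaces.

\section{Preliminaries and auxiliary results}\label{pr}

We follow the terminology of \cite{AHS,KPS,LT2}. The singular value sequence of
an operator $x$ is denoted by $\mu(x)$, so that $\|x\|_{C_F}=\|\mu(x)\|_F$. The
symbol $\oplus$ stands for disjoint sums of sequences and for direct sums of
operators, and $\prec\prec$ for submajorization. We write $[L]=\{1,\dots,L\}$, and
$[L]^k$ is the set of \emph{strictly increasing} $k$-tuples from $[L]$.

In Sections \ref{pr} and \ref{neg}, the letter $C$ denotes constants which depend
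only on the spaces $E,F$ and on the exponents $p,s,\kappa$ attached to them below.

\subsection{Symmetric function spaces}
Let $E$ be a symmetric space on $(0,1)$ with fundamental function $\phi_E$, and
let $\gamma_{\phi_E}\le\delta_{\phi_E}$ be the dilation exponents of $\phi_E$.
Suppose that $1/s<\gamma_{\phi_E}\le\delta_{\phi_E}<1/p$. Then, for some
$\gamma>1/s$,
\begin{equation}\label{dil}
C^{-1}u^{1/p}\phi_E(v)\le\phi_E(uv)\le Cu^{\gamma}\phi_E(v),\qquad 0<u,v\le1 .
\end{equation}
Divide $(0,1)$ into $n$ equal intervals, called \emph{cells}. For
$x=(x_i)\in L_s(0,1)^n$ set
$$
(J_nx)\Big(\frac{i-1+\omega}{n}\Big)=\frac{x_i(\omega)}{\phi_E(1/n)}
\quad(0<\omega<1),\qquad \|x\|_{(n)}=\|J_nx\|_E .
$$

\begin{lemma}\label{cells}
We have $L_s(0,1)\subset E$, and there is $C_0$, independent of $n$, such that:
\begin{enumerate}[\rm(i)]
\item if at most $d\le n$ of the $x_i$ are nonzero, then
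$\|x\|_{(n)}\le C_0d^{1/p}\big(\frac1d\sum_i\|x_i\|_{L_s}^s\big)^{1/s}$;
\item if $|x_i|\ge M$ on a set of measure $u$ for some $i$, then
$\|x\|_{(n)}\ge C_0^{-1}Mu^{1/p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z\in L_s$ is supported on a set of measure at most $v$, then
$$
z^*\le\sum_{l\ge0}z^*(2^{-l-1}v)\chi_{(0,2^{-l}v)}
\le v^{-1/s}\|z\|_{L_s}\sum_{l\ge0}2^{(l+1)/s}\chi_{(0,2^{-l}v)} .
$$
By \eqref{dil}, $\|z\|_E\le C\phi_E(v)v^{-1/s}\|z\|_{L_s}$. For (i), take $z=J_nx$
and $v=d/n$, and use $\phi_E(d/n)\le Cd^{1/p}\phi_E(1/n)$. Assertion (ii) follows
from the left inequality in \eqref{dil}.
\end{proof}

\subsection{Ideals of type 2}\label{ideals}
Let $F$ be a symmetric sequence space of Rademacher type $2$. Equivalently, $F$ is
$2$-convex and $s$-concave for some $2<s<\infty$ \cite[Section 1.f]{LT2}. After a
symmetric renorming, both constants equal $1$ \cite[Proposition 1.d.8]{LT2} and
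the unit vectors have norm $1$. We write $\|\cdot\|$ for the norms of $F$ and of
$C_F$. Then $\|x\|_{C_s}\le\|x\|\le\|x\|_{C_2}$.

The $2$-concavification $Z=F_{(2)}$ is a symmetric Banach sequence space, and
$\|x\|^2=\|x^*x\|_{C_Z}$. The norms of $F$ and $Z$ are order continuous, and hence
monotone with respect to $\prec\prec$. We use four known facts.

\begin{enumerate}[\rm(F1)]
\item $\mu(x)-\mu(y)\prec\prec\mu(x-y)$ \cite{Mi}. Since disjoint sums preserve
submajorization,
$\|\bigoplus_j(\mu(x_j)-\mu(y_j))\|\le\|\bigoplus_j(x_j-y_j)\|$.
\item $F$ is a complex interpolation space $[F_0,\ell_2]_{2/s}$, where $F_0$ is
symmetric and has the Fatou property. This is Pisier's theorem \cite{Pi79}, whose
construction preserves symmetry. Consequently $C_F=[C_{F_0},C_2]_{2/s}$
\cite{Ar,DDP}.
\item If $\eta:\mathbb R\to\mathbb R$ is $1$-Lipschitz and $\eta(0)=0$, then
$\|\eta(x)-\eta(y)\|\le C\|x-y\|$ for self-adjoint $x,y\in C_F$. Indeed, the Schur
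multipliers given by the divided differences of $\eta$ are uniformly bounded on
$C_u$ for each $1<u<\infty$ \cite{PS}. By Boyd's theorem and \cite{Ar}, $C_F$ is
an interpolation space between two such classes.
\item For self-adjoint $b_c\in C_F$ and independent random signs $\epsilon_c$, we
have $\bE\|\sum_c\epsilon_cb_c\|^2\le C\|\sum_cb_c^2\|_{C_Z}$ \cite{LPX}.
\end{enumerate}
For a random element $Y$ of $C_F$ we put $\tn{Y}=(\bE\|Y\|^2)^{1/2}$.

\begin{lemma}\label{bessel}
Let $(\xi_c)$ be a finite orthonormal system of real random variables, let $Y$ be
a self-adjoint random element of $C_F$ with $\tn Y<\infty$, and let
$b_c=\bE\,\xi_cY$. Then $\sum_cb_c^2\le\bE Y^2$, and
$$
\Big\|\bigoplus_cb_c\Big\|^2\le\Big\|\sum_cb_c^2\Big\|_{C_Z}\le\tn Y^2 .
$$
\end{lemma}
\begin{proof}
For every vector $v$, Bessel's inequality gives $\sum_c|b_cv|^2\le\bE|Yv|^2$. This
proves the operator inequality, and the last estimate follows. The other estimate
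follows from $\bigoplus_cb_c^2\prec\prec\sum_cb_c^2$ \cite[Lemma 3.3.7]{LSZ}.
\end{proof}

\subsection{The Ornstein--Uhlenbeck semigroup}
Let $g=(g_c)$ and $\hat g$ be independent standard Gaussian vectors of the same
finite dimension. Put $g^{[t]}=e^{-t}g+\sqrt{1-e^{-2t}}\,\hat g$ and
$P_tH(g)=\hat\bE H(g^{[t]})$, where $\hat\bE$ integrates over $\hat g$. If $H$ is a
Borel function of polynomial growth, then $P_tH$ is smooth and
$$
\partial_cP_tH(g)=(e^{2t}-1)^{-1/2}\,
\hat\bE\big[\hat g_c\,(H(g^{[t]})-H(g))\big].
$$
For $H$ with self-adjoint values in $C_F$, Lemma \ref{bessel} therefore gives
\begin{equation}\label{grad}
\sum_c\big(\partial_cP_tH(g)\big)^2\le\frac1{2t}\,
\hat\bE\big(H(g^{[t]})-H(g)\big)^2 .
\end{equation}
Nelson's theorem \cite{Ne} states that $P_t$ is a contraction from $L_u$ to $L_v$
whenever $1<u\le v<\infty$ and $e^{-2t}\le(u-1)/(v-1)$.

The next lemma says that a function of moderate size which is stable under small
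noise is also stable under changes in a sparse random set of variables. Smoothing
plays a similar role in \cite{MN08,NS}.

\begin{lemma}\label{sparse}
Let $I$ be a finite set and $t_i>0$ for $i\in I$. Let $B\subset I$ be a random set
with $\bP(i\in B)\le\beta t_i$ for all $i$. Suppose that, conditionally on $B$,
each of $G=(G_i)_{i\in I}$ and $G'=(G_i')_{i\in I}$ is a family of independent
standard Gaussian vectors, and that $G_i=G_i'$ for $i\notin B$. Put
$P=\bigotimes_iP_{t_i}$. Then, for every square integrable $C_F$-valued function
$H$,
$$
\tn{H(G)-H(G')}\le2\,\tn{H(G)-PH(G)}+C\beta^{1/s}\,\tn{H(G)} .
$$
\end{lemma}
\begin{proof}
Let $\bE_B$ denote integration over the variables indexed by $B$. Consider the
operator $S$ which sends $H$ to the function $(B,G)\mapsto(PH-\bE_BPH)(G)$. It has
norm at most $2$ between the $L_2$-spaces with values in any Banach space.

For Hilbert-space-valued $H$, use the expansion in Hermite polynomials. Suppose
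that such a polynomial involves exactly the vectors $G_i$, $i\in I'$, and put
$u=\sum_{i\in I'}t_i$. Then $P$ multiplies it by a number in $[0,e^{-u}]$. The
operator $\mathrm{id}-\bE_B$ fixes it if $B$ meets $I'$, which has probability at
most $\beta u$, and annihilates it otherwise. So in this case
$\|S\|^2\le\sup_u\beta ue^{-2u}\le\beta$.

By (F2) and complex interpolation, $\tn{SH}\le C\beta^{1/s}\tn{H(G)}$. It remains
to note that $\bE_BPH(G)=\bE_BPH(G')$, and that $(B,G)$ and $(B,G')$ have the same
distribution.
\end{proof}

\subsection{Transposition estimates}
We call a finite family of nonnegative sequences \emph{layered} if no interval
$(2^{v-1},2^v]$, $v\in\mathbb Z$, contains values of two different members of the
family.

\begin{defn}\label{transp}
Let $\kappa\ge1$. A symmetric sequence space $F$ satisfies a
\emph{$\kappa$-transposition estimate} if there are $D,s\in[1,\infty)$ such that
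\begin{equation}\label{tr}
\frac1m\sum_{j=1}^m\Big\|\bigoplus_{i=1}^ku_{ji}\Big\|_F
\le D\Big(\frac1k\sum_{i=1}^k\Big\|\bigoplus_{j=1}^mu_{ji}\Big\|_F^s\Big)^{1/s}
\end{equation}
whenever $m\ge k^\kappa$ and $(u_{ji})_{j\le m,\,i\le k}$ is a layered family in
$F$.
\end{defn}

The exponent $s$ in \eqref{tr} can always be increased. Examples are given in
Lemma \ref{examples}.

\subsection{A consequence of Ramsey's theorem}

\begin{lemma}\label{ramsey}
For $k\in\mathbb N$ and $A,\varepsilon>0$ there is $L$ with the following
property. Let numbers $\nu_b(c,c')\ge0$ be given for $b\in[L]^k$ and
$1\le c<c'\le L$. Suppose that $\sum_u\nu_b(z_{u-1},z_u)\le A$ for all $b$ and all
$z_0<z_1<\cdots$ in $[L]$. Then $[L]$ contains points
$$
c_0^-<c_0<a_1<c_1^-<c_1<c_1^+<a_1'<a_2<\dots<a_k<c_k^-<c_k<c_k^+<a_k'
$$
such that $\nu_{b(i)}(c_{i-1}^-,c_i^+)\le\varepsilon$ for all $i\le k$. Here $b(i)$
is obtained from $a=(a_1,\dots,a_k)$ by replacing $a_i$ with $a_i'$.
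\end{lemma}
\begin{proof}
For each $i\le k$, colour the $(k+2)$-tuples
$$
b_1<\dots<b_{i-1}<c<c'<b_i<\dots<b_k
$$
according to whether $\nu_b(c,c')\le\varepsilon$. If $L$ is large, there is a set
with more than $5k+2+A/\varepsilon$ elements which is homogeneous for all $k$
colourings. Fix $i$, and let $b$ consist of the first $i-1$ and the last $k-i+1$
elements of this set. The other elements form more than $A/\varepsilon$ consecutive
pairs $c<c'$, and one of them satisfies $\nu_b(c,c')\le\varepsilon$. So this is the
colour of the whole set, and any $5k+2$ of its points will do.
\end{proof}

\section{Lack of coarse and uniform embeddings into ideals of type 2}\label{neg}

This section is devoted to the following result.

\begin{proposition}\label{prp}
Let $F$ be a symmetric sequence space of Rademacher type $2$ which satisfies a
$\kappa$-transposition estimate. Let $E$ be a symmetric space on $(0,1)$ with
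$$
0<\gamma_{\phi_E}\le\delta_{\phi_E}<\frac1{2\kappa}.
$$
Then $E$ embeds neither coarsely nor uniformly into $C_F$.
\end{proposition}

Fix $p>2\kappa\ge2$ with $\delta_{\phi_E}<1/p$. Fix
$s>\max(2,1/\gamma_{\phi_E})$ such that $F$ is $s$-concave and \eqref{tr} holds,
and renorm $F$ as in Subsection \ref{ideals}.

\subsection{Normalization of the embedding}
Suppose that $f_0:E\to C_F$ is a coarse or a uniform embedding. Replacing $f_0$ by
$\left(\begin{smallmatrix}0&f_0\\f_0^*&0\end{smallmatrix}\right)$, we may assume
that its values are self-adjoint. Let $\Lambda>0$ be arbitrary. We will prove that
$\Lambda\le C$, which is absurd.

For either kind of embedding there are $t,R_0>0$ such that
$0<\omega_{f_0}(t)<\infty$ and $\rho_{f_0}(R_0)\ge3\Lambda\omega_{f_0}(t)$.
Subdividing segments, we get
$$
\|f_0(tx)-f_0(ty)\|\le\omega_{f_0}(t)(1+\|x-y\|_E).
$$
Choose a countably valued Borel map $x\mapsto\bar x$ of $L_s(0,1)$ into itself
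with $\|x-\bar x\|_E\le1$. Put $f(x)=f_0(t\bar x)/(3\omega_{f_0}(t))$ and
$R=2+R_0/t$. Then $f$ is a Borel map on $L_s(0,1)$, and
\begin{equation}\label{f}
\|f(x)-f(y)\|\le1+\|x-y\|_E,\qquad
\|f(x)-f(y)\|\ge\Lambda\ \text{ if }\ \|x-y\|_E\ge R .
\end{equation}
Since $p>2$, we can fix $M\ge1$ such that
\begin{equation}\label{M}
C_0^{-1}M(48M^2)^{-1/p}\ge R .
\end{equation}
Since $\kappa/p<1/2$, we can then fix $T\in\mathbb N$ such that
\begin{equation}\label{T}
m^{1/p}M^3T^{-1/2}\le1,\qquad\text{where }k=2T\text{ and }m=\lceil k^\kappa\rceil .
\end{equation}

\subsection{Random functions in one cell}
Consider powers of two
$$
192M^2\le N_1<\dots<N_K ,
$$
to be specified later. A \emph{noise} is a family $g=(g_l)_{l\le K}$ of random
step functions on $(0,1)$ such that $g_l$ is constant on the dyadic intervals of
length $1/N_l$, and all $N_1+\dots+N_K$ values are independent standard Gaussian
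variables. Thus a noise is a standard Gaussian vector. We call the indices $l$
\emph{levels} and the tuples $a\in[K]^k$ \emph{profiles}.

Let $\psi(u)=\min\{1,(2-4M^2|u|)_+\}$. This function is $4M^2$-Lipschitz, and for a
standard Gaussian variable $\xi$ we have
\begin{equation}\label{psi}
\tau:=\bE\psi(\xi)^2\le M^{-2},\qquad \bP(\psi(\xi)=1)\ge M^{-2}/6 .
\end{equation}
For a profile $a$ and independent noises $g,\tilde g,h$, define functions on
$(0,1)$ by
$$
X_a(g)=\frac M{\sqrt T}\sum_{i=T+1}^{2T}g_{a_i},\qquad
\theta_a=\psi\Big(\frac1{\sqrt T}\sum_{i=1}^Th_{a_i}\Big).
$$
Put $g_l^-=g_l\cos\theta_a+\tilde g_l\sin\theta_a$ for $l>a_T$, and $g_l^-=g_l$
otherwise. For $l>a_T$ the function $\theta_a$ is constant on the dyadic intervals
of length $1/N_l$. Conditioning on $h$, we see that $g^-$ is again a noise. Set
$$
X_a^+=X_a(g),\qquad
X_a^-=X_a(g^-)=X_a(g)\cos\theta_a+X_a(\tilde g)\sin\theta_a .
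$$
At each point of $(0,1)$, both functions are centred Gaussian variables of
variance $M^2$. Hence all moments of $\|X_a^\pm\|_{L_s}/M$ are bounded
independently of $T$, $K$ and $(N_l)$. In particular, for some $C_1$ depending only
on $C_0$ and $s$,
\begin{equation}\label{C1}
\bE\big(1+C_0\|X_a^+-X_a^-\|_{L_s}\big)^s\le(C_1M)^s .
\end{equation}

\begin{lemma}\label{one}
\begin{enumerate}[\rm(i)]
\item If the profiles $a,b$ differ in only one entry, then
$(\bE\|X_a^\pm-X_b^\pm\|_{L_s}^s)^{1/s}\le CM^3T^{-1/2}$.
\item With probability at least $1/2$, we have $|X_a^+-X_a^-|\ge M$ on a set of
measure at least $1/(48M^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $a_i\ne b_i$. If $i>T$, then $\theta_a=\theta_b$, and $X_a^\pm-X_b^\pm$ is
at each point a centred Gaussian variable of variance $2M^2/T$. If $i\le T$, then
$X_a^+=X_b^+$ and
$$
|X_a^--X_b^-|\le4M^2T^{-1/2}|h_{a_i}-h_{b_i}|\,
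\big(|X_a(g)|+|X_a(\tilde g)|\big).
$$
In both cases the estimate follows by integration.

(ii) Let $\zeta$ be the measure of the set where $|X_a^+-X_a^-|\ge M$. Given that
$\theta_a(\omega)=1$, the difference at $\omega$ is a centred Gaussian variable of
variance $(2-2\cos1)M^2$. Its modulus is at least $M$ with probability greater than
$1/4$. So $\bE\zeta\ge1/(24M^2)$ by \eqref{psi}. Moreover, $\zeta$ is an average of
$N_{a_1}$ independent variables with values in $[0,1]$. By Chebyshev's inequality,
$\bP(\zeta<\bE\zeta/2)\le4/(N_{a_1}\bE\zeta)\le1/2$.
\end{proof}

Thus $X_a^+$ and $X_a^-$ are far apart. The next lemma shows that the large
singular values cannot register this. Hypercontractivity enters its proof as in
the work of Kahn, Kalai and Linial \cite{KKL} and of Friedgut \cite{Fr}, and the
rotation argument is that of Maurey and Pisier \cite{Pi86}.

\begin{lemma}\label{flat}
For every $\lambda>0$ there is $N(\lambda)$, depending only on $\lambda$, $M$, $F$,
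$s$ and $C_0$, with the following property. Let $\varphi$ be a Borel map from
$L_s(0,1)$ to the self-adjoint part of $C_F$ such that
$\|\varphi(x)-\varphi(y)\|\le1+C_0\|x-y\|_{L_s}$. If $N_{a_1}\ge N(\lambda)$, then
$$
\bE\big\|\big(\mu(\varphi(X_a^+)-\varphi(X_a^-))-\lambda\big)_+\big\|\le C .
$$
\end{lemma}
\begin{proof}
Put $N=N_{a_1}$. In this proof, $A$ denotes constants depending only on $\lambda$,
$M$, $F$, $s$ and $C_0$. The symbol $o(1)$ denotes quantities tending to $0$ as
$N\to\infty$, at a rate depending only on the same data.

\emph{Step 1: truncation and smoothing.}
We may assume that $\varphi(0)=0$. Let
$\eta(u)=\operatorname{sign}(u)(|u|-\lambda/2)_+$ and
$H(g)=\eta(\varphi(X_a(g)))$. The operators $\varphi(X_a^+)-\varphi(X_a^-)$ and
$H(g)-H(g^-)$ differ by at most $\lambda$ in the uniform norm. So it suffices to
prove that
\begin{equation}\label{goal}
\bE\|H(g)-H(g^-)\|\le C .
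\end{equation}
By (F3),
\begin{equation}\label{Hlip}
\|H(g)-H(g')\|\le C\big(1+\|X_a(g)-X_a(g')\|_{L_s}\big).
\end{equation}
Also, $\|\eta(x)\|_{C_2}^2\le(\lambda/2)^{2-s}\|x\|_{C_s}^s$, and therefore
$\bE\|H(g)\|_{C_2}^4\le A$.

Put $t=M^{-2}$, $V=P_tH$ and $b_c=\partial_cV(g)$. Here $c$ runs over the
coordinates of $g$ at the levels $a_{T+1},\dots,a_{2T}$. At each point,
$X_a(g)-X_a(g^{[t]})$ is a centred Gaussian variable of variance at most
$2tM^2=2$. So \eqref{Hlip} and \eqref{grad} give
\begin{equation}\label{V}
\tn{H(g)-V(g)}\le C,\qquad \bE\Big\|\sum_cb_c^2\Big\|_{C_Z}\le CM^2 .
\end{equation}

\emph{Step 2: removal of the influential intervals.}
Each coordinate $c$ corresponds to a dyadic interval on which $\theta_a$ has a
constant value $\theta_c$. For $i\le N$, let $\Gamma_i$ be the set of coordinates
whose interval lies in $[\frac{i-1}N,\frac iN]$. Define nonnegative functions of
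$g$ by
$$
w_i^2=\sum_{c\in\Gamma_i}\|b_c\|_{C_2}^2,\qquad
v_i^2=\sum_{c\in\Gamma_i}\|\partial_cP_{t/2}H(g)\|_{C_2}^2 .
$$
Taking traces in \eqref{grad}, we obtain $\bE(\sum_iv_i^2)^2\le A$. Since
$\partial_cV=e^{-t/2}P_{t/2}\partial_cP_{t/2}H$, we have $w_i\le P_{t/2}v_i$. In
particular, $\sum_i\bE w_i^2\le A$. Let $u=1+3e^{-t}\in(2,4)$. By Nelson's theorem,
$$
\sum_i(\bE w_i^4)^{u/4}\le\sum_i\bE v_i^u
\le\bE\Big(\sum_iv_i^2\Big)^{u/2}\le A .
$$
Let $S\subset[N]$ consist of $\lfloor\sqrt N\rfloor$ indices with the largest
values of $\bE w_i^4$. For $i\notin S$ we have $(\bE w_i^4)^{u/4}\le A/\sqrt N$.
Hence
\begin{equation}\label{infl}
\sum_{i\notin S}\bE w_i^4\le A\,(A/\sqrt N)^{(4-u)/u}=o(1).
\end{equation}

\emph{Step 3: rotation.}
Put $\theta_c^*=0$ if $c\in\Gamma_i$ for some $i\in S$, and $\theta_c^*=\theta_c$
otherwise. For $0\le z\le1$ define
$$
g(z)_c=g_c\cos(z\theta_c^*)+\tilde g_c\sin(z\theta_c^*),\qquad
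\tilde g(z)_c=-g_c\sin(z\theta_c^*)+\tilde g_c\cos(z\theta_c^*).
$$
The triple $(g(z),\tilde g(z),h)$ is distributed as $(g,\tilde g,h)$, and
$\frac d{dz}g(z)_c=\theta_c^*\tilde g(z)_c$. Integrating in $z$, and then applying
(F4) to the signs of the $\tilde g_c$, we get
\begin{equation}\label{rot}
\bE\|V(g(1))-V(g)\|\le\bE\Big\|\sum_c\theta_c^*\tilde g_cb_c\Big\|
\le C\Big(\bE\Big\|\sum_{i\notin S}Y_i\Big\|_{C_Z}\Big)^{1/2},
\end{equation}
where $Y_i=\sum_{c\in\Gamma_i}\theta_c^2\tilde g_c^2b_c^2$.

Conditionally on $g$, the positive operators $Y_i$ are independent. Their
conditional means are $\bar Y_i=\tau\sum_{c\in\Gamma_i}b_c^2$, and
$\bE(\|Y_i\|_{C_1}^2\mid g)\le3w_i^4$. By \eqref{psi} and \eqref{V},
$$
\bE\Big\|\sum_{i\notin S}\bar Y_i\Big\|_{C_Z}\le C\tau M^2\le C .
$$
If $Z=\ell_1$, the linearity of the trace now shows that the right-hand side of
\eqref{rot} is at most $C$.

If $Z\ne\ell_1$, its fundamental function satisfies $\phi_Z(d)/d\to0$ as
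$d\to\infty$. Put $Q=\sum_{i\notin S}(Y_i-\bar Y_i)$. Then $\bE\|Q\|_{C_1}\le A$.
By conditional orthogonality and \eqref{infl}, $\bE\|Q\|_{C_2}^2=o(1)$. For every
$d\in\mathbb N$, the sequence $\mu(Q)$ is submajorized by the sequence with $d$
entries equal to $\|Q\|_{C_2}+\|Q\|_{C_1}/d$ and all other entries zero. Therefore
$$
\bE\|Q\|_{C_Z}\le\phi_Z(d)\,o(1)+A\phi_Z(d)/d .
$$
This is at most $1$ if first $d$ and then $N$ are taken large. So, for large $N$,
the right-hand side of \eqref{rot} is again at most $C$.

By \eqref{V}, it follows that $\bE\|H(g(1))-H(g)\|\le C$. Finally, $X_a(g(1))$ and
$X_a(g^-)$ agree outside a fixed set of measure at most $N^{-1/2}$. By
\eqref{Hlip},
$$
\bE\|H(g(1))-H(g^-)\|\le C(1+MN^{-1/(2s)}).
$$
This proves \eqref{goal} for large $N$.
\end{proof}

\subsection{Random configurations}
Let $L$ be given by Lemma \ref{ramsey} for $k$, $A=m(C_1M)^s$ and
$\varepsilon=m^{-s}$. Put $K=mL$, and let $W=\binom Kk$ be the number of profiles.
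Since $p>2$, we can choose positive integers $n_K,n_{K-1},\dots,n_1$, \emph{in this
order}, so that
\begin{equation}\label{n}
\beta_l^{1/s}Md_l\le1,\quad\text{where}\quad
\beta_l=W^2M^2n_l^{2/p-1},\quad
d_l=m+\sum_{b\in[K]^k,\ b_k>l}n_{b_k}.
\end{equation}
Put $n=m+\sum_{b\in[K]^k}n_{b_k}$ and $f_n=f\circ J_n$. None of these choices
depends on $(N_l)$.

We use $n$ labels. The labels $1,\dots,m$ are \emph{test labels}. The others
receive fixed profiles, each profile $b$ being used $n_{b_k}$ times. Given
$a\in[L]^k$, the test label $j$ receives the profile
$$
a^j=\big(a_1+(j-1)L,\dots,a_k+(j-1)L\big).
$$
A uniformly distributed random permutation $\sigma$ of $[n]$ sends the label $j$ to
the cell $\sigma(j)$. Each cell carries its own copy of $(g,\tilde g,h)$. These
copies are independent of each other and of $\sigma$.

For $\epsilon\in\{\pm1\}^m$, define a random element
$x^a(\epsilon)\in L_s(0,1)^n$ as follows. For $j\le m$, the cell $\sigma(j)$
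contains $X_{a^j}^+$ or $X_{a^j}^-$, according to the sign of $\epsilon_j$. Any
other cell contains $X_b^+$, where $b$ is the profile of its label. Each function
is computed from the noises of its own cell. Put
$$
\Delta_j^a=2^{-m}\sum_\epsilon\epsilon_jf_n(x^a(\epsilon)),\qquad j\le m .
$$
Let $D_j^a(\epsilon)$ be half of the difference between the values of
$f_n(x^a(\cdot))$ obtained by setting the $j$-th coordinate of $\epsilon$ equal to
$1$ and to $-1$. Then $\Delta_j^a$ is the average of $D_j^a(\epsilon)$ over
$\epsilon$. By \eqref{f}, Lemma \ref{cells} and \eqref{C1},
\begin{equation}\label{bound}
\bE\|D_j^a(\epsilon)\|^s\le(C_1M)^s,\qquad\bE\|\Delta_j^a\|^s\le(C_1M)^s .
\end{equation}

For a nonnegative sequence $x$ and an interval $J$, let $x|_J$ be the sequence
obtained from $x$ by replacing all values outside $J$ with $0$.

\begin{lemma}\label{loc}
The numbers $N_l$ and powers of two $\lambda_1>\dots>\lambda_K$ can be chosen so
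that
$$
\bE\big\|\mu(\Delta_j^a)|_{(\lambda_{l'},\lambda_l]}\big\|\ge\Lambda/4-C
$$
whenever $a\in[L]^k$, $j\le m$, $1\le l<\min a^j$ and $\max a^j\le l'\le K$.
\end{lemma}
\begin{proof}
Steps 1 and 2 hold for every choice of $(N_l)$. Fix $a$ and $j$, and put
$D=D_j^a(1,\dots,1)$. By Lemmas \ref{cells}(ii) and \ref{one}(ii), together with
\eqref{f} and \eqref{M},
\begin{equation}\label{low}
\bE\|D\|\ge\Lambda/4 .
\end{equation}

Let $\pi(i)$ be the profile of the label in the cell $i$, and let
$I_b=\pi^{-1}(b)$. Let $G=(G_i)_{i\le n}$ consist of the noises $g$ of all the
cells, and put $x_\pi(G)=(X_{\pi(i)}(G_i))_{i\le n}$. Then
$x^a(\epsilon)=x_\pi(G^\epsilon)$, where $G^\epsilon$ is obtained by replacing $g$
with $g^-$ in the cells $\sigma(j')$ with $\epsilon_{j'}=-1$. Conditionally on
$\sigma$, the vector $G^\epsilon$ is standard Gaussian. Conditionally on $\pi$, the
cells $\sigma(1),\dots,\sigma(m)$ are independent and uniformly distributed in the
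disjoint sets $I_{a^1},\dots,I_{a^m}$.

For $i\in I_b$ put $t_i=(WM|I_b|^{1/p})^{-2}$, and let $P=\bigotimes_iP_{t_i}$.
Since $|I_b|\ge n_{b_k}$, we have
\begin{equation}\label{rate}
|I_b|^{-1}\le\beta_{b_k}t_i,\qquad i\in I_b .
\end{equation}
Let $G^*=(G_i^{[t_i]})_{i\le n}$. Applying Lemma \ref{cells}(i) to each of the $W$
sets $I_b$ and summing, we get, for fixed $\pi$,
\begin{equation}\label{noise}
\big(\bE\|x_\pi(G)-x_\pi(G^*)\|_{(n)}^2\big)^{1/2}\le C .
\end{equation}
The same bound holds if only some of the cells are perturbed.

\emph{Step 1: comparison of $\Delta_j^a$ with $D$.}
Fix $\epsilon$. Condition on $\pi$, on $\sigma(j)$ and on the three noises of the
cell $\sigma(j)$. Then $D=H(G)$ and $D_j^a(\epsilon)=H(G^\epsilon)$ for a single
function $H$ of the noises of the remaining cells. By \eqref{rate}, Lemma
\ref{sparse} applies with $B=\{\sigma(j'):j'\le m,\ j'\ne j\}$ and
$\beta=\max_l\beta_l$. We then integrate over the conditioning. By \eqref{f} and
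\eqref{noise} we have $\tn{H-PH}\le C$, and by \eqref{bound} we have
$\tn H\le C_1M$. In view of \eqref{n}, this gives $\tn{D-D_j^a(\epsilon)}\le C$.
Averaging over $\epsilon$, we obtain
\begin{equation}\label{add}
\tn{D-\Delta_j^a}\le C .
\end{equation}

\emph{Step 2: removal of the later levels.}
Let $l=\max a^j$. Let $y_\pi(G)$ be obtained from $x_\pi(G)$ by putting $0$ in all
cells $i$ with $\max\pi(i)>l$. There are at most $d_l$ such cells. Consider now
$$
H(G)=f_n(x_\pi(G))-f_n(y_\pi(G)).
$$
By \eqref{f} and Lemma \ref{cells}, $\tn H\le CMd_l$. By \eqref{noise},
$\tn{H-PH}\le C$. Let $G'=G^\epsilon$, where $\epsilon$ equals $-1$ only in its
$j$-th coordinate, and put
$$
D_0=\tfrac12\big(f_n(y_\pi(G))-f_n(y_\pi(G'))\big).
$$
Then $2(D-D_0)=H(G)-H(G')$. Apply Lemma \ref{sparse} conditionally on $\pi$, with
$B=\{\sigma(j)\}$ and $\beta=\beta_l$. By \eqref{n},
\begin{equation}\label{late}
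\tn{D-D_0}\le C .
\end{equation}
Only the levels $1,\dots,l$ occur in $D_0$. So its distribution does not depend on
$N_{l+1},\dots,N_K$.

\emph{Step 3: choice of $N_l$ and $\lambda_l$.}
Start with any power of two $N_1\ge192M^2$. Suppose that $N_1,\dots,N_l$ and
$\lambda_1,\dots,\lambda_{l-1}$ have been chosen. The distribution of $D_0$ is then
determined for each of the finitely many pairs $(a,j)$ with $\max a^j=l$. By order
continuity and dominated convergence, there is a power of two $\lambda_l$, smaller
than the preceding ones, such that $\bE\|\min(\mu(D_0),\lambda_l)\|\le1$ for all
these pairs. If $l<K$, choose a power of two $N_{l+1}>N_l$ with
$N_{l+1}\ge N(\lambda_l)$.

Now let $l<\min a^j$ and $l'\ge\max a^j$. By the choice just made, (F1),
\eqref{add} and \eqref{late},
$$
\bE\|\min(\mu(\Delta_j^a),\lambda_{l'})\|\le C .
$$
Next, condition on $\sigma$ and on the noises of all cells except $\sigma(j)$.
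Regarded as a function of this cell, $f_n$ satisfies the hypothesis of Lemma
\ref{flat}, and $N_{\min a^j}\ge N(\lambda_l)$. Hence
$\bE\|(\mu(D)-\lambda_l/2)_+\|\le C$. By (F1) and \eqref{add},
$$
\bE\|(\mu(\Delta_j^a)-\lambda_l/2)_+\|\le C .
$$
Every nonnegative sequence $x$ satisfies
$$
x\le x|_{(\lambda_{l'},\lambda_l]}+\min(x,\lambda_{l'})+2(x-\lambda_l/2)_+ .
$$
Since $\bE\|\Delta_j^a\|\ge\Lambda/4-C$ by \eqref{low} and \eqref{add}, the lemma
follows.
\end{proof}

\subsection{Proof of Proposition \ref{prp}}
\begin{proof}
Fix $(N_l)$ and $(\lambda_l)$ as in Lemma \ref{loc}, and write
$\mu_j^a=\mu(\Delta_j^a)$.

Suppose that $a,b\in[L]^k$ differ in one entry. We apply (F1), and then Lemma
\ref{bessel} to the system $(\epsilon_j)$ on $\{\pm1\}^m$. This gives
$$
\Big\|\bigoplus_{j=1}^m(\mu_j^a-\mu_j^b)\Big\|^2
\le\Big\|\bigoplus_{j=1}^m(\Delta_j^a-\Delta_j^b)\Big\|^2
\le2^{-m}\sum_\epsilon\big\|f_n(x^a(\epsilon))-f_n(x^b(\epsilon))\big\|^2 .
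$$
The elements $x^a(\epsilon)$ and $x^b(\epsilon)$ differ only in the $m$ test cells.
So \eqref{f}, Lemmas \ref{cells}(i) and \ref{one}(i), and \eqref{T} yield
\begin{equation}\label{adj}
\Big(\bE\Big\|\bigoplus_{j=1}^m(\mu_j^a-\mu_j^b)\Big\|^s\Big)^{1/s}
\le1+Cm^{1/p}M^3T^{-1/2}\le C .
\end{equation}

For $1\le c<c'\le L$ and $b\in[L]^k$ put
$$
U_j(c,c')=\big(\lambda_{(j-1)L+c'},\lambda_{(j-1)L+c}\big],\qquad
\nu_b(c,c')=\sum_{j=1}^m\bE\big\|\mu_j^b|_{U_j(c,c')}\big\|^s .
$$
By the $s$-concavity of $F$ and \eqref{bound}, these numbers satisfy the
hypothesis of Lemma \ref{ramsey} with $A=m(C_1M)^s$. Let $a$, $b(i)$, $c_i$ and
$c_i^\pm$ be provided by that lemma, so that
\begin{equation}\label{gap}
\nu_{b(i)}(c_{i-1}^-,c_i^+)\le m^{-s},\qquad i\le k .
\end{equation}
Put $u_{ji}=\mu_j^a|_{U_j(c_{i-1},c_i)}$. The intervals $U_j(c_{i-1},c_i)$ are
pairwise disjoint and their endpoints are powers of two. So the family $(u_{ji})$
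is layered.

Let $v\in U_j(c_{i-1},c_i)$ and $v'\ge0$. Either $v\le2|v-v'|$, or $v/2<v'\le2v$.
In the second case $v'\in U_j(c_{i-1}^-,c_i^+)$. Therefore, coordinatewise,
$$
u_{ji}\le2\,\big|\mu_j^a-\mu_j^{b(i)}\big|
+2\,\mu_j^{b(i)}|_{U_j(c_{i-1}^-,c_i^+)} .
$$
By \eqref{adj}, \eqref{gap} and the triangle inequality,
\begin{equation}\label{col}
\Big(\bE\Big\|\bigoplus_{j=1}^mu_{ji}\Big\|^s\Big)^{1/s}\le C+2m\cdot m^{-1}\le C,
\qquad i\le k .
\end{equation}
On the other hand, $\bigoplus_iu_{ji}$ is equimeasurable with
$\mu_j^a|_{U_j(c_0,c_k)}$. Since $c_0<a_1$ and $a_k<c_k$, Lemma \ref{loc} gives
\begin{equation}\label{row}
\bE\Big\|\bigoplus_{i=1}^ku_{ji}\Big\|\ge\Lambda/4-C,\qquad j\le m .
\end{equation}
Recall that $m\ge k^\kappa$. Taking expectations in \eqref{tr} and using
\eqref{col} and \eqref{row}, we obtain $\Lambda\le C$. Since $\Lambda$ was
arbitrary, this is a contradiction.
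\end{proof}

\section{Existence of embeddings}\label{pos}

The following construction combines coordinatewise snowflaking, used for
$\ell_p$-spaces in \cite{AB}, with Davis's embedding of spaces with an
unconditional basis into symmetric spaces \cite{Da}.

\begin{proposition}\label{exist}
Let $2<p<\infty$, $2\le r<\infty$ and $pr/2\le q<\infty$. There are an $r$-convex
and $q$-concave symmetric sequence space $F$ and a map $f:L_p(0,1)\to F$ such that
$\|f(x)-f(y)\|_F\asymp\|x-y\|_{L_p}^{2/r}$.
\end{proposition}
\begin{proof}
Let $(h_n)$ be the Haar system, normalized in $L_p$. By Paley's theorem, $L_p(0,1)$
is isomorphic to the sequence lattice $X$ with the norm
$\|(\sum_nx_n^2h_n^2)^{1/2}\|_{L_p}$. This lattice is $2$-convex and $p$-concave.
By \cite{As}, there are $d\in\mathbb N$ and $w:\mathbb R\to\ell_r^d$ such that
$w(0)=0$ and $\|w(u)-w(v)\|\asymp|u-v|^{2/r}$. Let $Y$ be the space of sequences
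$(y_n)\subset\ell_r^d$ with the norm $\|(\|y_n\|^{r/2})_n\|_X^{2/r}$. Then
$$
\|(w(x_n))_n-(w(x_n'))_n\|_Y\asymp\|x-x'\|_X^{2/r}.
$$
The lattice $Y$ is $r$-convex and $(pr/2)$-concave, hence $q$-concave. After
renumbering, we regard it as a space of scalar sequences whose unit vectors form a
normalized $1$-unconditional basis. It remains to embed $Y$ linearly into a
suitable $F$.

Put $\alpha=\frac12(\frac1r-\frac1q)>0$. Choose positive integers $k_n$ growing so
fast that $\sum_nk_n^{-\alpha}<\infty$ and
$\sum_{n\ne n'}\min(k_n/k_{n'},k_{n'}/k_n)^\alpha\le1$. Define
$$
|x|_n=\inf\{k_n^{-\alpha}\|y\|_{\ell_r}+k_n^\alpha\|z\|_{\ell_q}:x=y+z\},\qquad
\|x\|_F=\|(|x|_n)_n\|_Y .
$$
This gives a symmetric sequence space $F\supset\ell_r$. Each norm $|\cdot|_n$ is
$r$-convex with constant $2$. It is also $q$-concave with constant $2$, since its
dual norm is the maximum of two $q'$-convex norms, where $1/q+1/q'=1$. Hence $F$ is
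$r$-convex and $q$-concave.

Let $v_n$ be disjointly supported sequences, where $v_n$ has $k_n$ nonzero entries,
all equal to $k_n^{-(1/r+1/q)/2}$. Averaging over the support shows that
$|v_{n'}|_n=\min(k_n/k_{n'},k_{n'}/k_n)^\alpha$. Thus, for a finite sum
$x=\sum_na_nv_n$,
$$
|a_n|\le|x|_n\le|a_n|+\|a\|_{\ell_\infty}\sum_{n'\ne n}|v_{n'}|_n .
$$
It follows that $\|a\|_Y\le\|x\|_F\le2\|a\|_Y$.
\end{proof}

\section{Applications}\label{app}

\begin{lemma}\label{examples}
\begin{enumerate}[\rm(i)]
\item A symmetric sequence space with an upper $r$-estimate and a lower
$q$-estimate, $1\le r\le q<\infty$, satisfies a $(q/r)$-transposition estimate.
\item The Lorentz spaces $\ell_{p,q}$, $1<p<\infty$, $1\le q<\infty$, and the
Orlicz spaces $\ell_\Psi$ with $\Psi\in\Delta_2^0$ satisfy a $1$-transposition
estimate.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(u_{ji})$ be as in Definition \ref{transp}. Put $y_j=\bigoplus_iu_{ji}$ and
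$z_i=\bigoplus_ju_{ji}$.

(i) By the upper estimate, H\"older's inequality and the lower estimate,
$$
\frac1m\sum_j\|y_j\|_F
\le C\,\frac{k^{1/r-1/q}}{m^{1/q}}\Big(\sum_{j,i}\|u_{ji}\|_F^q\Big)^{1/q}
\le C\,\frac{k^{1/r}}{m^{1/q}}\Big(\frac1k\sum_i\|z_i\|_F^q\Big)^{1/q}.
$$
For $m\ge k^{q/r}$ this is \eqref{tr}.

(ii) We have the standard equivalence
$$
\|x\|_{\ell_{p,q}}^q\asymp\sum_{v\in\mathbb Z}2^{vq}\,
\big|\{n:2^{v-1}<|x_n|\le2^v\}\big|^{q/p}.
$$
Its right-hand side is additive over disjoint sums of layered families. So the
computation in (i) applies with $r=q$.

In the Orlicz case we may assume that $\Psi(uv)\le Cu^s\Psi(v)$ for some $s<\infty$
and all $u\ge1$, $v>0$. The modular $\varrho(x)=\sum_n\Psi(|x_n|)$ is additive over
disjoint sums, and
$$
\|x\|_{\ell_\Psi}\le1+\varrho(x),\qquad
\varrho(x)\le C(1+\|x\|_{\ell_\Psi}^s).
$$
We prove \eqref{tr} for all families, layered or not. By homogeneity, suppose that
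$\sum_i\|z_i\|_{\ell_\Psi}^s=k$. Then
$\sum_j\varrho(y_j)=\sum_i\varrho(z_i)\le2Ck$. Hence
$\frac1m\sum_j\|y_j\|_{\ell_\Psi}\le1+2C$ for $m\ge k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{exist} shows that (iv) implies (iii). Condition (iii) implies (i)
and (ii), since $F$ is isometric to a space of diagonal operators in $C_F$.

Suppose that $q/r<p/2$, and let $F$ be $r$-convex and $q$-concave. Then $F$ has
type $2$, and it satisfies a $\kappa$-transposition estimate with $\kappa=q/r$. Both
dilation exponents of $\phi_{L_p}$ equal $1/p<1/(2\kappa)$. By Proposition
\ref{prp}, conditions (i) and (ii) fail. The last assertion is the case $r=q$,
$F=\ell_q$.
\end{proof}

\begin{theorem}\label{LO}
Let $E$ be a symmetric space on $(0,1)$ with
$0<\gamma_{\phi_E}\le\delta_{\phi_E}<1/2$. Let $F$ be a Lorentz space
$\ell_{p_2,q_2}$ or an Orlicz space $\ell_\Psi$ of Rademacher type $2$. Then $E$
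embeds neither coarsely nor uniformly into $C_F$. Moreover, there is no coarse or
uniform embedding
\begin{enumerate}[\rm(i)]
\item of $L_{p_1,q_1}(0,1)$ into $C_{p_2,q_2}$, if $2<p_1,p_2<\infty$,
$1\le q_1\le\infty$ and $2\le q_2<\infty$;
\item of $L_\Phi(0,1)$ into $C_{\ell_\Psi}$, if $\Phi$ is equivalent on
$[1,\infty)$ to a $p$-convex Orlicz function for some $p>2$, and
$\Psi\in\Delta_2^0$ is equivalent on $[0,1]$ to a $2$-convex one.
\end{enumerate}
\end{theorem}
\begin{proof}
The first assertion follows from Proposition \ref{prp} and Lemma
\ref{examples}(ii). In (i) and (ii), the sequence space is $2$-convex and has
finite concavity (see \cite[Section 2]{AHS}), so it has type $2$.

In (i), the fundamental function of the domain is equivalent to $t^{1/p_1}$. In
(ii), it is $1/\Phi^{-1}(1/t)$, whose upper dilation exponent is at most $1/p$. Its
lower exponent is positive if $\Phi\in\Delta_2^\infty$. If
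$\Phi\notin\Delta_2^\infty$, then $L_\Phi(0,1)$ contains an isomorphic copy of
$\ell_\infty$, and hence of $L_3(0,1)$, to which the first assertion applies.
\end{proof}

Together with known results, Theorem \ref{main} gives the complete answer for
Schatten classes.

\begin{cor}
Let $1\le p,q<\infty$. Then $L_p(0,1)$ embeds coarsely (or uniformly) into $C_q$ if
and only if $p\le2$.
\end{cor}
\begin{proof}
The case $p\le2$ was recalled in the introduction. Let $p>2$. For $q\ge2$ apply
Theorem \ref{main}. For $q<2$, even $\ell_p$ has no such embedding into $C_q$. This
follows from \cite{MN08} when $q>1$, since $C_q$ then has cotype $2$ and nontrivial
type, and it is shown in \cite{JLW} when $q=1$.
\end{proof}

Our proof uses the $2$-convexity of $F$, so it leaves the following case open.

\begin{quest}
Let $2<p<\infty$ and $1\le q<2$. Is there a coarse or uniform embedding of
$L_{p,q}(0,1)$ into $C_{p,q}$?
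\end{quest}

\begin{thebibliography}{99}

\bibitem{AB} F. Albiac, F. Baudier, \emph{Embeddability of snowflaked metrics with
applications to the nonlinear geometry of the spaces $L_p$ and $\ell_p$ for
$0<p<\infty$}, J. Geom. Anal. 25 (2015), 1--24.

\bibitem{Ar} J. Arazy, \emph{Some remarks on interpolation theorems and the
boundness of the triangular projection in unitary matrix spaces}, Integral
Equations Operator Theory 1 (1978), 453--495.

\bibitem{AL} J. Arazy, J. Lindenstrauss, \emph{Some linear topological properties
of the spaces $C_p$ of operators on Hilbert space}, Compositio Math. 30 (1975),
81--111.

\bibitem{As} P. Assouad, \emph{Plongements lipschitziens dans $\mathbb R^n$}, Bull.
Soc. Math. France 111 (1983), 429--448.

\bibitem{AHS} S. Astashkin, J. Huang, F. Sukochev, \emph{Lack of isomorphic
embeddings of symmetric function spaces into operator ideals}, arXiv:2007.03907.

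\bibitem{Ba} F. Baudier, \emph{Quantitative nonlinear embeddings into Lebesgue
sequence spaces}, arXiv:1210.0588.

\bibitem{BL} F. Baudier, G. Lancien, \emph{Asymptotic and nonlinear geometries of
Banach spaces and their interactions}, arXiv:2512.00817.

\bibitem{Da} W. J. Davis, \emph{Embedding spaces with unconditional bases}, Israel
J. Math. 20 (1975), 189--191.

\bibitem{DDP} P. Dodds, T. Dodds, B. de Pagter, \emph{Fully symmetric operator
spaces}, Integral Equations Operator Theory 15 (1992), 942--972.

\bibitem{Fr} E. Friedgut, \emph{Boolean functions with low average sensitivity
depend on few coordinates}, Combinatorica 18 (1998), 27--35.

\bibitem{GH} C. Gao, J. Huang, \emph{Isomorphic embeddings of $L_q(0,1)$ into
Lorentz--Schatten ideals}, arXiv:2611.15176.

\bibitem{HSZ} J. Huang, F. Sukochev, D. Zanin, \emph{Lack of isomorphic embedding
from Lorentz function spaces into Lorentz operator ideals}, arXiv:2609.27826.

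\bibitem{JLW} Y. Jiao, S. Luo, L. Wu, \emph{The sharp scale inequality for the
Schatten trace class}, arXiv:2610.21445.

\bibitem{KKL} J. Kahn, G. Kalai, N. Linial, \emph{The influence of variables on
Boolean functions}, Proc. 29th IEEE FOCS (1988), 68--80.

\bibitem{KR} N. Kalton, N. L. Randrianarivony, \emph{The coarse Lipschitz geometry
of $\ell_p\oplus\ell_q$}, Math. Ann. 341 (2008), 223--237.

\bibitem{KPS} S. Krein, Yu. Petunin, E. Semenov, \emph{Interpolation of linear
operators}, Amer. Math. Soc., 1982.

\bibitem{LT2} J. Lindenstrauss, L. Tzafriri, \emph{Classical Banach spaces II},
Springer, 1979.

\bibitem{LSZ} S. Lord, F. Sukochev, D. Zanin, \emph{Singular traces: theory and
applications}, De Gruyter, 2013.

\bibitem{LPX} F. Lust-Piquard, Q. Xu, \emph{The little Grothendieck theorem and
Khintchine inequalities for symmetric spaces of measurable operators}, J. Funct.
Anal. 244 (2007), 488--503.

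\bibitem{MN04} M. Mendel, A. Naor, \emph{Euclidean quotients of finite metric
spaces}, Adv. Math. 189 (2004), 451--494.

\bibitem{MN08} M. Mendel, A. Naor, \emph{Metric cotype}, Ann. of Math. 168 (2008),
247--298.

\bibitem{Mi} L. Mirsky, \emph{Symmetric gauge functions and unitarily invariant
norms}, Quart. J. Math. 11 (1960), 50--59.

\bibitem{NS} A. Naor, G. Schechtman, \emph{Metric $X_p$ inequalities}, Forum Math.
Pi 4 (2016), e3.

\bibitem{Ne} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973),
211--227.

\bibitem{Pi79} G. Pisier, \emph{Some applications of the complex interpolation
method to Banach lattices}, J. Analyse Math. 35 (1979), 264--281.

\bibitem{Pi86} G. Pisier, \emph{Probabilistic methods in the geometry of Banach
spaces}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\bibitem{PS} D. Potapov, F. Sukochev, \emph{Operator-Lipschitz functions in
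Schatten--von Neumann classes}, Acta Math. 207 (2011), 375--389.

\bibitem{Sw} K. \'Swi\c{e}cicki, \emph{There is no equivariant coarse embedding of
$L_p$ into $\ell_p$}, arXiv:2012.00097.

\end{thebibliography}
\end{document}
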